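# Symmetry implies capacity on the Gaussian channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that doubly transitive binary linear codes achieve the capacity of the binary-input additive white Gaussian noise (AWGN) channel under bit-MAP decoding. The bit error probability is at most $\exp(-\Omega(\log N/(\log\log N)^2))$. It follows that BCH codes achieve this capacity with vanishing block error probability. Vanishing bit error needs only transitivity and large stabilizer orbits, so it also holds for Berman codes, BiD codes and cyclic codes of prime length. The results extend to arbitrary i.i.d. fading known to the receiver.

## 1. Introduction

### Previous results

Kudekar, Kumar, Mondelli, Pfister, Şaşoğlu and Urbanke [1] proved that doubly transitive linear codes achieve capacity on the erasure channel under bit-MAP decoding. For Reed–Muller and BCH codes they also obtained vanishing block error. Kumar, Calderbank and Pfister [2] weakened double transitivity to a condition on stabilizer orbits. Whether symmetry alone gives capacity on a channel that makes errors has remained open.

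Reed–Muller codes achieve capacity on all binary memoryless symmetric channels, by Reeves and Pfister [3] for bit error and by Abbe and Sandon [4] for block error. These proofs and their extensions [5] use *nesting*: the code must project onto shorter codes of almost the same rate. The required property is not known for BCH codes or for general doubly transitive codes.

For BCH codes on the AWGN channel with signal-to-noise ratio $t$, the best previous guarantee I know follows from Hązła, Samorodnitsky and Sberlo [6]. It covers rates below the cutoff rate $1-\log_2(1+e^{-t/2})$, which is strictly less than capacity. The improvement in [7] requires linear minimum distance.

Berman and BiD codes [8, 9] are algebraic alternatives to Reed–Muller codes, and BiD codes have asymptotically larger minimum distance. Jain and Natarajan [10] study the decoding of BiD codes on the AWGN channel. These codes were known to achieve capacity only for erasures.

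### New results

We write a binary linear code as a subgroup $\mathcal C\le\{\pm1\}^N$, with coordinates $0,\dots,N-1$ and rate $R=N^{-1}\log_2|\mathcal C|$. Suppose its permutation automorphism group is transitive. Let $\ell(\mathcal C)$ be the smallest size of an orbit of the stabilizer of $0$ on $\{1,\dots,N-1\}$. Double transitivity means $\ell(\mathcal C)=N-1$.

A *Gaussian channel* maps $X_i$ to $(T_i,\sqrt{T_i}X_i+W_i)$. Here the $W_i$ are independent standard Gaussians, and the $T_i\in[0,\infty]$ are i.i.d. and independent of $(X,W)$. The value $T_i=\infty$ reveals $X_i$. Constant $T_i=t$ gives the AWGN channel, whose capacity we denote by $\mathsf C(t)$. Rayleigh fading and the erasure channel are other examples.

Fix a Gaussian channel. Let $\mathcal C_n$ be binary linear codes of lengths $N=N_n\to\infty$, with $\limsup R_n$ less than the capacity. Let $P_b$ be the bit-MAP error probability, averaged over coordinates.

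**Theorem A.** *If the codes are transitive and $\ell(\mathcal C_n)\to\infty$, then $P_b\to0$.*

**Theorem B.** *If the codes are doubly transitive, there is $c>0$ such that, for all large $n$,*
$$P_b\le\exp\big(-c\log N/(\log\log N)^2\big).$$

**Corollary C.** *The following hold on every Gaussian channel, at every rate below capacity.*

1. *Primitive narrow-sense binary BCH codes, extended or not, have vanishing block error probability under maximum-likelihood decoding. On the AWGN channel this probability is $\exp(-\Omega(N/\log N))$.*
2. *The abelian codes $\mathscr C_{\rm A}(m,\mathscr W)$ of length $3^m$ in [10] have vanishing bit error probability. These include all BiD codes and their duals.*
3. *Binary cyclic codes have vanishing bit error probability if the least prime factor of their length tends to infinity. These include the quadratic residue codes.*

### The idea

Below capacity, a code bit is correlated with a smooth function $g$ of the other channel outputs. In the limit, $g$ is a function of independent Gaussian variables, each a polynomial in the noise. We evaluate these variables twice: at the true noise, and at the noise inferred from a codeword drawn from the posterior.

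Symmetry forces the relevant variables to have matching gradients in the two evaluations. The output is log-concave given both codewords, and this forces the values to match too. But $g$ changes sign when the two codewords differ at the bit. So they almost never differ there.

Theorem B comes from a separate argument that makes a small error probability much smaller.

## 2. Conventions and standard tools

Products of vectors are coordinatewise, and $\mathbf 1$ is the all-ones vector. We write $|\cdot|$ for the Euclidean norm of a vector or tensor, and $\|\cdot\|_q$ for the $L^q$ norm. The codeword $X$ is uniform on $\mathcal C$. We may assume $|\mathcal C|>1$, so by transitivity each $X_i$ is uniform.

For the AWGN output $Y=\sqrt tX+W$, put $M(t)=\mathbb E\operatorname{Var}(X_0\mid Y)$. This is nonincreasing in $t$, and $P_b\le M(t)/2$.

We use the following standard facts, where $\xi$ is a standard Gaussian vector; see [11, 12].

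* **Hypercontractivity.** The operator $\mathsf T_rf(w)=\mathbb Ef(rw+\sqrt{1-r^2}\,\xi)$ multiplies the $k$th Wiener chaos by $r^k$. It satisfies $\|\mathsf T_rf\|_q\le\|f\|_2$ for $q\le1+r^{-2}$.
* **Poincaré inequalities.** A density $e^{-\Psi}$ with $\nabla^2\Psi\succeq\mathrm{Id}$ satisfies $\operatorname{Var}f\le\mathbb E|\nabla f|^2$. A standard Gaussian convolved with a law supported in a ball of radius $a$ satisfies $\operatorname{Var}f\le e^{4a^2}\mathbb E|\nabla f|^2$ [13].
* **Log-Sobolev inequality.** Together with Jensen's inequality it gives $2\mathbb E|\nabla f|^2\ge\mathbb Ef^2\log(\mathbb Ef^2/(\mathbb Ef)^2)$ for $f=f(\xi)\ge0$.
* **Level-one inequality.** If $0\le f\le1$ and $\mathbb Ef(\xi)=a$, then $|\mathbb E[\xi f(\xi)]|^2\le2a^2\log(1/a)$.

Finally, every memoryless channel satisfies
$$I(X;Y)=\sum_iI(X_i;Y_i\mid Y_{<i})\ge\sum_iI(X_i;Y_i\mid Y_{\sim i}),\tag{1}$$
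where $Y_{\sim i}$ omits coordinate $i$.

## 3. Theorem A on the AWGN channel

Fix $0<t_0<t$ and $\delta>0$ such that $R_n\le\mathsf C(t_0)-\delta$ for large $n$. We usually omit the index $n$.

Given $Y=\sqrt tX+W$, draw $X'$ from the posterior, independently of $X$. Set
$$U=XY,\qquad U'=X'Y,\qquad c=XX'.$$
Then $U'=cU$, and both $U$ and $U'$ have law $\mu=\mathcal N(\sqrt t\mathbf 1,\mathrm{Id})$. Also $\mathbb P(c_0=-1)=M(t)/2$. We must show that this probability tends to zero.

### 3.1 Log-concavity given two codewords

**Lemma 1.** *For every polynomial $p$,*
$$\mathbb E\big(p(U)-p(U')\big)^2\le\mathbb E\big|\nabla p(U)-c\,\nabla p(U')\big|^2.$$

*Proof.* Let $\Phi(y)=\log\sum_{x\in\mathcal C}e^{x\cdot y}$. This function is convex and invariant under multiplication by codewords. By Bayes' rule, the density of $U$ given $c$ is proportional to
$$\exp\big(-|u|^2/2+\sqrt t\,(\mathbf 1+c)\cdot u-\Phi(\sqrt t\,u)\big).$$
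It therefore satisfies the Poincaré inequality with constant $1$. It is also invariant under $u\mapsto cu$, so $p(u)-p(cu)$ has conditional mean zero. Apply the Poincaré inequality to this function and average over $c$. ∎

### 3.2 A smooth estimator and its derivatives

For a tuple $\mathbf i=(i_1,\dots,i_k)$, write $\partial_{\mathbf i}=\partial_{i_1}\cdots\partial_{i_k}$ and $x^{\mathbf i}=x_{i_1}\cdots x_{i_k}$. For a set $S$, write $x^S=\prod_{i\in S}x_i$. Put $r=\sqrt{t_0/t}$ and $q=1+1/r>2$.

**Lemma 2.** *There is a smooth function $g:\mathbb R^N\to[-1,1]$ with the following properties.*

1. *$g(xu)=x_0g(u)$ for every $x\in\mathcal C$.*
2. *$\mathbb Eg(U)\ge\delta$, and the $k$th chaos component of $g$ in $L^2(\mu)$ has norm at most $r^k$.*
3. *For each fixed $k$ and $l\in\{0,1\}$, there are numbers $b_{\mathbf i}\ge\|\nabla^l\partial_{\mathbf i}g(U)\|_q$, indexed by $k$-tuples, with*
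$$\sum_{\mathbf i}b_{\mathbf i}^2=O(1),\qquad\max_j\sum_{\mathbf i\ni j}b_{\mathbf i}^2=O(1/\ell(\mathcal C)).$$

*Proof.* Let $Z=\sqrt{t_0}X+W$ and $f(Z)=\mathbb E[X_0\mid Z_{\sim0}]$. Linearity gives $f(xz)=x_0f(z)$. By (1), transitivity and data processing,
$$R\ge I(X_0;Z_0\mid Z_{\sim0})\ge\mathsf C(t_0)-I(X_0;Z_{\sim0})\ge\mathsf C(t_0)-\mathbb Ef(Z)^2.$$
The last step uses $1-h_2((1+a)/2)\le a^2$, where $h_2$ is binary entropy.

Put $f_*(w)=f(\sqrt{t_0}\mathbf 1+w)$. Then $\mathbb Ef_*(\xi)=\mathbb E[X_0f(Z)]=\mathbb Ef(Z)^2\ge\delta$. Define $g(u)=\mathbb Ef(ru+\sqrt{1-r^2}\,\xi)$. Property 1 is inherited from $f$. Property 2 follows from $g(\sqrt t\mathbf 1+w)=\mathsf T_rf_*(w)$.

For property 3, take $b_{\mathbf i}=\|\nabla^l\partial_{\mathbf i}\mathsf T_{\sqrt r}f_*\|_2$. Hypercontractivity gives the $L^q$ bound. Exponential decay of the chaos components gives $\sum b_{\mathbf i}^2=O(1)$. The quantity $\sum_{\mathbf i\ni j}b_{\mathbf i}^2$ vanishes for $j=0$ and is constant on stabilizer orbits. Its sum over $j$ is at most $k\sum b_{\mathbf i}^2$, which proves the last bound. ∎

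The next lemma is a decorrelation statement in the spirit of the pinning lemma [14]. It needs no perturbation of the channel.

**Lemma 3.** *Fix $k$ and $\eta>0$. For every $\psi:\mathcal C\to[-1,1]$ there is a set $J$ of $O_{k,\eta,t}(1)$ coordinates such that*
$$\mathbb E\big|\operatorname{Cov}(\psi(X),X^S\mid Y)\big|\le\eta\qquad\text{whenever }|S|\le k\text{ and }S\cap J=\emptyset.$$

*Proof.* Let $\varphi(Y)=\mathbb E[\psi\mid Y]$, so that $\partial_j\varphi=\sqrt t\operatorname{Cov}(\psi,X_j\mid Y)$. Gaussian integration by parts gives
$$\mathbb E\big[X_jW_j(\psi-\varphi)^2\big]=-2\mathbb E\big[X_j(\psi-\varphi)\partial_j\varphi\big]=-2t^{-1/2}\,\mathbb E(\partial_j\varphi)^2.$$
The variables $X_jW_j$ are orthonormal. Bessel's inequality therefore gives $\sum_j(\mathbb E(\partial_j\varphi)^2)^2\le4t$. So the set $J=\{j:\mathbb E(\partial_j\varphi)^2>\zeta\}$ has size at most $4t/\zeta^2$.

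Let $S$ avoid $J$, with $|S|\le k$, and put $\bar\varphi=\mathbb E[\psi\mid Y_{S^c}]$. Given $Y_{S^c}$, the law of $Y_S$ is a standard Gaussian convolved with a law supported in a ball of radius $\sqrt{kt}$. Hence $\|\varphi-\bar\varphi\|_2^2\le e^{4kt}k\zeta$.

For $S'\subseteq S$ we have $\mathbb E[Y^{S'}\mid X,Y_{S^c}]=t^{|S'|/2}X^{S'}$. Thus
$$\mathbb E\big[(\psi-\bar\varphi)X^{S'}\mid Y_{S^c}\big]=t^{-|S'|/2}\,\mathbb E\big[(\varphi-\bar\varphi)Y^{S'}\mid Y_{S^c}\big],$$
and this has $L^1$ norm $O_{k,t}(\sqrt\zeta)$. Expand the indicator of each value of $X_S$ in the characters $X^{S'}$. This gives
$$\big\|\mathbb E[\psi\mid X_S,Y_{S^c}]-\bar\varphi\big\|_1=O_{k,t}(\sqrt\zeta).$$
Since $\mathbb E[\psi\mid X_S,Y_{S^c}]=\mathbb E[\psi\mid X_S,Y]$, we conclude that
$$\mathbb E\big|\operatorname{Cov}(\psi,X^S\mid Y)\big|\le\big\|\mathbb E[\psi\mid X_S,Y]-\varphi\big\|_1=O_{k,t}(\sqrt\zeta).$$
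Take $\zeta$ small. ∎

By Lemma 2, $g(U')=c_0g(U)$. We now show that all derivatives of $g$ along deterministic tensors obey the same rule asymptotically.

**Lemma 4.** *Fix $k$. Let $a$ be a deterministic $k$-tensor with $|a|=O(1)$, and put $g_a=\langle a,\nabla^kg\rangle$. Then*
$$\mathbb E\big(g_a(U)-c_0g_a(U')\big)^2\to0,\qquad\mathbb E\big|\nabla g_a(U)-c_0c\,\nabla g_a(U')\big|^2\to0.$$

*Proof.* Differentiating the identity $g(xy)=x_0g(y)$ gives
$$\Theta(x,y):=x_0g_a(xy)=\sum_{\mathbf i}a_{\mathbf i}x^{\mathbf i}\partial_{\mathbf i}g(y).$$
The two quantities in the lemma are, for $l=0$ and $l=1$ respectively,
$$\mathbb E\big|\nabla_y^l\Theta(X,Y)-\nabla_y^l\Theta(X',Y)\big|^2
=2\sum_{\mathbf i,\mathbf j}a_{\mathbf i}a_{\mathbf j}\,\mathbb E\Big[\nabla^l\partial_{\mathbf i}g(Y)\cdot\nabla^l\partial_{\mathbf j}g(Y)\,\operatorname{Cov}(X^{\mathbf i},X^{\mathbf j}\mid Y)\Big].$$
The covariances are bounded by $1$, and $|\nabla^l\partial_{\mathbf i}g(Y)|=|\nabla^l\partial_{\mathbf i}g(U)|$. Put $w_{\mathbf i}=|a_{\mathbf i}|b_{\mathbf i}$. Hölder's inequality bounds the expression by
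$$2\sum_{\mathbf i,\mathbf j}w_{\mathbf i}w_{\mathbf j}\Big(\mathbb E\big|\operatorname{Cov}(X^{\mathbf i},X^{\mathbf j}\mid Y)\big|\Big)^{1-2/q}.$$

By Cauchy–Schwarz, $\sum w_{\mathbf i}=O(1)$ and $\max_j\sum_{\mathbf i\ni j}w_{\mathbf i}=O(\ell^{-1/2})$. For each $\mathbf i$, apply Lemma 3 to $\psi(X)=X^{\mathbf i}$, and split the tuples $\mathbf j$ according to whether they meet $J$. The total is $O(\eta^{1-2/q})+O_\eta(\ell^{-1/2})$. Let $n\to\infty$ and then $\eta\to0$. ∎

### 3.3 Gaussian coordinates

We need a limiting form of the decomposition of polynomials into almost Gaussian pieces, due to De and Servedio [15]; see also Herry, Malicet and Poly [16]. We give a proof because we must keep track of derivatives.

Fix a nonprincipal ultrafilter. For the rest of Section 3, limits in $n$ are taken along it. It suffices to prove $\lim\mathbb P(c_0=-1)=0$ for every such ultrafilter.

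Let $\mathcal H_k$ be the Hilbert space of $L^2$-bounded sequences in the $k$th chaos of $\mu_n$, modulo sequences whose norm tends to zero. Let $\mathcal P$ be the algebraic direct sum of the $\mathcal H_k$. By hypercontractivity, $\mathcal P$ is an algebra, and multiplication is continuous in bounded degree. Expectations of elements of $\mathcal P$ are understood as limits.

For $p\in\mathcal H_k$ with $k\ge1$, define the constant tensor $a_p=\nabla^kp/k!$ and the operator $D_p=\langle a_p,\nabla^k\,\cdot\,\rangle$. Integration by parts gives
$$\mathbb E[pf]=\mathbb E[D_pf]\qquad(f\in\mathcal P).\tag{2}$$

Call $p$ *primitive* if it is orthogonal to every product $ff'$ with $f\in\mathcal H_l$, $f'\in\mathcal H_{k-l}$ and $0<l<k$. For such products, $\mathbb E[pff']=k!\lim\langle a_p,a_f\otimes a_{f'}\rangle$. So $p$ is primitive exactly when each flattening of $a_p$ into an $N^l\times N^{k-l}$ matrix has operator norm tending to zero.

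We write $\mathrm{He}_\alpha$ for the monic multivariate Hermite polynomials. Multi-indices have finite support.

**Lemma 5.** *Let $p=(p_j)$ be a countable orthonormal family of primitives, with $p_j\in\mathcal H_{d_j}$. Write $D_j=D_{p_j}$.*

1. *$D_j(Q(p))=(\partial_jQ)(p)$ for every polynomial $Q$. The joint law of the $p_j$ converges to that of independent standard Gaussians.*
2. *$\mathrm{He}_\alpha(p)\in\mathcal H_{d\cdot\alpha}$, where $d\cdot\alpha=\sum_jd_j\alpha_j$.*
3. *$\nabla p_i\cdot\nabla p_j=d_j\delta_{ij}$ in $\mathcal P$.*

*Moreover, given countably many elements of $\mathcal P$, the family $p$ can be chosen so that they all lie in the closed span of the $\mathrm{He}_\alpha(p)$.*

*Proof.* Expand $D_j(ff')$ by Leibniz's rule. Each mixed term is bounded by a constant times a flattening norm of $a_{p_j}$ times $|\nabla^lf|\,|\nabla^{d_j-l}f'|$. These terms vanish in $\mathcal P$, so $D_j$ is a derivation.

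Next, $D_jp_i=\delta_{ij}$. This is clear if $d_i<d_j$, and it follows from (2) if $d_i=d_j$. If $d_i>d_j$, the tensor of $D_jp_i$ is a multiple of a flattening of $a_{p_i}$ applied to $a_{p_j}$, so it tends to zero. This proves the chain rule in part 1. Now (2) gives $\mathbb E[p_jQ(p)]=\mathbb E[\partial_jQ(p)]$, which forces the joint moments to be standard Gaussian.

The recursion $\mathrm{He}_{\alpha+e_j}=x_j\mathrm{He}_\alpha-\partial_j\mathrm{He}_\alpha$ and (2) give $\mathbb E[\mathrm{He}_\alpha(p)f]=\mathbb E[D^\alpha f]$. This vanishes when $\deg f<d\cdot\alpha$. Since $\mathrm{He}_\alpha(p)$ has degree at most $d\cdot\alpha$, part 2 follows.

Let $\mathsf N$ be the operator that multiplies the $k$th chaos by $k$. The product rule for the Ornstein–Uhlenbeck generator gives
$$2\nabla p_i\cdot\nabla p_j=(d_i+d_j)p_ip_j-\mathsf N(p_ip_j).$$
By part 2, $p_ip_j-\delta_{ij}\in\mathcal H_{d_i+d_j}$. This proves part 3.

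For the last assertion, let $\mathcal Q$ be the unital algebra generated by all primitives. By Gram–Schmidt within each degree and part 2, $\mathcal Q$ is closed under taking chaos components. We show by induction that $\mathcal Q\cap\mathcal H_k$ is dense in $\mathcal H_k$.

An element of $\mathcal H_k$ orthogonal to $\mathcal Q\cap\mathcal H_k$ is orthogonal to $\mathcal Q$. By the induction hypothesis and continuity of multiplication, it is primitive. It then belongs to $\mathcal Q$, so it is zero. Finally, approximating countably many elements uses only countably many primitives, which we orthonormalize. ∎

Apply the lemma to the chaos components of $g$. We obtain an expansion $g=\sum_\alpha F_\alpha\mathrm{He}_\alpha(p)$ with
$$F_0\ge\delta,\qquad\sum_{d\cdot\alpha=k}\alpha!\,F_\alpha^2\le r^{2k}.\tag{3}$$
Let $\gamma$ be the standard Gaussian product measure on sequences $x=(x_j)$. Define
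$$F(x)=\sum_\alpha F_\alpha\mathrm{He}_\alpha(x),\qquad F^\beta=\partial^\beta F.$$
Let $\mathcal E$ be the Hilbert space of sequences with $\|v\|_{\mathcal E}^2=\sum_jd_jv_j^2<\infty$. By (3), $F^\beta\in L^2(\gamma)$ and $\nabla F^\beta\in L^2(\gamma;\mathcal E)$. Both have exponentially decaying chaos components.

Fix $\beta$. Let $Q_s$ be $\partial^\beta$ applied to the $s$th partial sum of the series for $F$, in any enumeration. Then $Q_s\to F^\beta$ and $\nabla Q_s\to\nabla F^\beta$ in these spaces. Also
$$\lim_{s\to\infty}\lim_n\Big(\|D^\beta g-Q_s(p)\|_2+\big\|\nabla\big(D^\beta g-Q_s(p)\big)\big\|_2\Big)=0.\tag{4}$$
To see (4), use Lemma 5 on each chaos component. The tails are uniformly small, because $D^\beta$ and $\nabla D^\beta$ have norm polynomial in $k$ on the $k$th chaos, while the components of $g$ decay exponentially.

### 3.4 Completion of the proof

Put $\Delta_j=\nabla p_j(U)-c\,\nabla p_j(U')$. Each of the countably many variables
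$$c_0,\qquad p_j(U),\qquad p_j(U'),\qquad\Delta_i\cdot\Delta_j$$
has bounded moments of every order. Their joint law and joint moments therefore converge along the ultrafilter. Call the limit variables $\chi$, $G_j$, $G'_j$ and $K_{ij}$. Both $G$ and $G'$ have law $\gamma$.

For finitely supported $v$, let $K[v]=\sum v_iv_jK_{ij}$. Lemma 5(3) gives $0\le K[v]\le4\|v\|_{\mathcal E}^2$. So, almost surely, $K$ extends to a bounded positive semidefinite form on $\mathcal E$.

We claim that for every $\beta$ and every deterministic $v\in\mathcal E$,
$$F^\beta(G')=\chi F^\beta(G)\quad\text{a.s.},\tag{5}$$
$$K[\nabla F^\beta(G)]=0\quad\text{a.s.},\tag{6}$$
$$\mathbb E(v\cdot G-v\cdot G')^2\le\mathbb EK[v].\tag{7}$$

Inequality (7) is Lemma 1 for finite sums $\sum v_jp_j$, extended by continuity. Equation (5) follows from (4) and Lemma 4, since $D^\beta g$ has the form $g_a$.

For (6), take $Q=Q_s$ and use the identity
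$$\begin{aligned}
\nabla(Q\circ p)(U)-c_0c\,\nabla(Q\circ p)(U')
={}&\sum_j\partial_jQ(p(U))\,\Delta_j\\
&+c\sum_j\big[\partial_jQ(p(U))-c_0\,\partial_jQ(p(U'))\big]\nabla p_j(U').
\end{aligned}$$
Take the limit in $n$ and then let $s\to\infty$. The left side tends to zero in $L^2$, by (4) and Lemma 4. By Lemma 5(3), the last sum has limiting mean square $\mathbb E\|\nabla Q_s(G)-\chi\nabla Q_s(G')\|_{\mathcal E}^2$. This tends to zero by (5), applied to the indices $\beta+e_j$. Hence $\mathbb EK[\nabla Q_s(G)]\to0$, which proves (6).

Now define
$$V(x)=\overline{\operatorname{span}}\,\{\nabla F^\beta(x):\beta\}\subseteq\mathcal E,\qquad
\mathcal Z=\{x:F^\beta(x)=0\text{ for all }\beta\}.$$
We show that $V(x)$ is almost surely a fixed subspace and that $\gamma(\mathcal Z)=0$.

Let $A$ be any $F^\beta$ or $\nabla F^\beta$. Choose $\eta>0$ so that its Hermite coefficients satisfy $\Sigma:=\sum_\alpha(1+\eta)^{|\alpha|}\alpha!\,\|A_\alpha\|^2<\infty$, where $|\alpha|=\sum_j\alpha_j$. Since $\binom kl\le\eta^{-l}(1+\eta)^k$, we have $\|\partial_j^lA\|_2^2\le l!\,\eta^{-l}\Sigma$. It follows that, for each real $h$,
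$$A(x+he_j)=\sum_{l\ge0}\frac{h^l}{l!}\partial_j^lA(x)\quad\text{for almost every }x.$$
Indeed, the series converges absolutely in $L^2$ and almost surely. The identity holds for finite truncations of $A$, and it passes to the limit because shifting $\gamma$ by $he_j$ gives an equivalent measure.

Using both $h$ and $-h$, we see that $V(x)$ and $\mathcal Z$ are invariant under each coordinate shift, up to null sets. Apply Kolmogorov's zero–one law to $\mathcal Z$, and to the functions $\operatorname{dist}(v,V(x))$ for $v$ in a countable dense subset of $\mathcal E$. We find that $V(x)$ equals a fixed subspace $V$ almost surely, and that $\gamma(\mathcal Z)\in\{0,1\}$. Since $\mathbb EF\ge\delta$, we have $\gamma(\mathcal Z)=0$.

By (6), $K$ vanishes on $V$ almost surely. By (7), $v\cdot G=v\cdot G'$ almost surely for every $v\in V$.

Since $\nabla F^\beta$ takes values in $V$, the chaos kernels of $F^\beta$ lie in tensor powers of the $\ell^2$-closure of $V$. Thus $F^\beta$ is a measurable function of countably many of the variables $v\cdot x$ with $v\in V$. It follows that
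$$F^\beta(G')=F^\beta(G)\quad\text{a.s., for every }\beta.$$
Comparing with (5), we see that $\chi=-1$ forces $G\in\mathcal Z$. Therefore $\mathbb P(\chi=-1)=0$, and $M(t)\to0$. This proves Theorem A on the AWGN channel. ∎

## 4. Theorem B on the AWGN channel

In this section the code is doubly transitive. Couple all the AWGN channels through $Y_t=tX+B_t$, where $B$ is a standard Brownian motion in $\mathbb R^N$.

With $\Phi$ as in Lemma 1, put $m=\nabla\Phi$ and $H=\nabla^2\Phi$. The posterior mean and covariance of $X$ are $m(Y_t)$ and $H_t=H(Y_t)$. The filtering equation $dm(Y_t)=H_t(dY_t-m(Y_t)\,dt)$ gives
$$M(t)-M(\tau)=\mathbb E\big(m_i(Y_\tau)-m_i(Y_t)\big)^2=\int_t^\tau\sum_j\mathbb E(H_\sigma)_{ij}^2\,d\sigma.\tag{8}$$
By linearity, (8) also holds conditionally on $X=\mathbf 1$. Under that conditioning,
$$\mathbb E(1-m_i(Y_t))=\mathbb E(1-m_i(Y_t))^2=M(t).$$

**Proposition 6.** *Fix $0<t_1<t_2$. There is a constant $C_0$ such that the following holds for all large $N$. Let $t\in[t_1,t_2]$, $M=M(t)$ and $L=\log(1/M)$. Suppose that*
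$$C_0\le L\le0.01\log N,\qquad\frac1{\log N}\le\epsilon\le\frac12,\qquad M(t+2\epsilon)\ge\tfrac34M.$$
*Then $\min(L,\epsilon\log N)\le C_0\log^2(L/\epsilon)$.*

*Proof.* Define a smoothed error vector and its negative Jacobian by
$$u(y)=\frac1\epsilon\int_\epsilon^{2\epsilon}\mathbb E\big[\mathbf 1-m(y+\sigma\mathbf 1+B_\sigma)\big]\,d\sigma,\qquad A=-\nabla u.$$
The matrix $A$ is an average of matrices $H$, so it is symmetric and positive semidefinite. Put $v=u+M\mathbf 1$ and $\Lambda=4L/\epsilon$. Then $M\le v_i\le3$ and $\Lambda\le\log^2N$. Unless indicated otherwise, these functions are evaluated at $Y\sim\mathcal N(t\mathbf 1,t\,\mathrm{Id})$.

**Step 1: four estimates.** We claim that
$$\mathbb Ev_i\le2M,\qquad M/4\le\mathbb Ev_i^2\le4M,\tag{9}$$
$$A_{ii}\le2v_i,\qquad\sum_jA_{ij}^2\le\Lambda v_i^2,\tag{10}$$
$$\sum_{j\ne i}\mathbb E\big[A_{ij}^2;\ |A_{ij}|>N^{-0.45}\big]\le\Lambda MN^{-\epsilon/(40t)},\tag{11}$$
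$$\mathbb E\|A\|_{\rm op}^2\le N^{0.68}.\tag{12}$$

The upper bounds in (9) follow from Jensen's inequality and the monotonicity of $M$. For the lower bound, (8) and the hypothesis give $\|u_i-(1-m_i)\|_2^2\le M/4$. Hence $\|u_i\|_2\ge\sqrt M/2$.

The first bound in (10) follows from $H_{ii}=1-m_i^2\le2(1-m_i)$. For the second, note that $u_i/2$ is a $[0,1]$-valued function convolved with $\mathcal N(0,\epsilon\,\mathrm{Id})$. The level-one inequality gives
$$|\nabla u_i|^2\le\frac2\epsilon u_i^2\log\frac2{u_i}\le\frac2\epsilon v_i^2\log\frac2M\le\Lambda v_i^2.$$

For (11), put $q=2+\epsilon/t$. Hypercontractivity, (8) and double transitivity give, for $j\ne i$,
$$\|A_{ij}\|_q^2\le\frac1\epsilon\int_{t+\epsilon}^{t+2\epsilon}\mathbb E(H_\tau)_{ij}^2\,d\tau\le b:=\frac M{\epsilon(N-1)}.$$
Each term of (11) is therefore at most $b\,(bN^{0.9})^{\epsilon/(2t)}$. Since $bN^{0.9}\le N^{-0.05}$, the bound follows.

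For (12), let $S_\tau=\int_{t+\epsilon}^\tau H_\sigma\,d\sigma$ and $S=S_{t+2\epsilon}$. The spectrum of $S$ has the same law for uniform $X$ as for $X=\mathbf 1$, so take $X$ uniform. For $\tau>\sigma$, compare the posterior mean with the estimator $(Y_\tau-Y_\sigma)/(\tau-\sigma)$. This gives the following bound, familiar from stochastic localization [17]:
$$\mathbb E\big[H_\tau\mid Y_{[0,\sigma]}\big]\preceq\min\big(N,(\tau-\sigma)^{-1}\big)\,\mathrm{Id}.$$
Hence $\Pi_\sigma:=\mathbb E[S-S_\sigma\mid Y_{[0,\sigma]}]$ has operator norm at most $1+\log N$.

We have $\operatorname{tr}S^3=3\int\operatorname{tr}(S_\tau^2H_\tau)\,d\tau$ and $S_\tau^2=\int_{t+\epsilon}^\tau(H_\sigma S_\sigma+S_\sigma H_\sigma)\,d\sigma$. With integrals over $[t+\epsilon,t+2\epsilon]$, it follows that
$$\begin{aligned}
\mathbb E\operatorname{tr}S^3&=3\int\mathbb E\operatorname{tr}\big((H_\sigma S_\sigma+S_\sigma H_\sigma)\Pi_\sigma\big)\,d\sigma\\
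&\le3(1+\log N)\,\mathbb E\Big(\int|H_\sigma|\,d\sigma\Big)^2\le3(1+\log N)\,\epsilon N.
\end{aligned}$$
The last step uses Cauchy–Schwarz and (8). By Jensen's inequality, $\mathbb E\|A\|_{\rm op}^3\le3N(1+\log N)/\epsilon^2$. This implies (12).

**Step 2: noise stability decays quickly.** Let $P_s$ be the Ornstein–Uhlenbeck semigroup of $\mathcal N(t\mathbf 1,t\,\mathrm{Id})$, acting as $e^{-ks}$ on the $k$th chaos. Let $\tilde Y$ be obtained from $Y$ by running this process for time $s$. A tilde denotes evaluation at $\tilde Y$.

Put $\rho(s)=\mathbb E[v_i\tilde v_i]$. This is independent of $i$ and nonincreasing in $s$. Its derivative is given by
$$-\rho'(s)=\frac{te^{-s}}N\sum_{i,j}\mathbb E[A_{ij}\tilde A_{ij}].\tag{13}$$
Apply the log-Sobolev inequality to $P_{s/2}v_i$ and use (9). This gives $-\rho'\ge\frac12\rho\log(\rho/(4M^2))$. So, if $C_0$ is large,
$$-\rho'(s)\ge\frac L5\rho(s)\qquad\text{whenever }\rho(s)\ge M^{3/2}.\tag{14}$$
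Since $\rho(0)\le4M$, it follows that $\rho(3)\le M^{3/2}$.

**Step 3: a comparison of $\rho(s)$ with $\rho(3s)$.** Put
$$\theta_j=\frac{\tilde v_j}{P_sv_j(Y)},\qquad\tilde\theta_j=\frac{v_j}{P_sv_j(\tilde Y)}.$$
We bound $N^{-1}\sum_{i,j}\mathbb E|A_{ij}\tilde A_{ij}|$ by covering its terms with four classes.

*(a) Terms with $i=j$.* By (10), they contribute at most $4\rho(s)$.

*(b) Terms with $i\ne j$ and $\max(|A_{ij}|,|\tilde A_{ij}|)>N^{-0.45}$.* By Cauchy–Schwarz and (9)–(11), they contribute at most $4\Lambda MN^{-\epsilon/(80t)}$.

*(c) Terms with $\theta_j\le\Lambda^2$ and $\tilde\theta_j\le\Lambda^2$.* Since $A$ is symmetric, (10) also bounds its columns. For such $j$,
$$\sum_i|A_{ij}\tilde A_{ij}|\le\Lambda v_j\tilde v_j\le\Lambda^5P_sv_j(Y)\,P_sv_j(\tilde Y).$$
These terms therefore contribute at most $\Lambda^5\rho(3s)$.

*(d) The remaining terms.* By exchangeability of $Y$ and $\tilde Y$, they contribute at most twice as much as the terms with $|A_{ij}|\le N^{-0.45}$ and $\theta_j>\Lambda^2$. Fix $i$, and let
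$$\Gamma=\sum_{j:\,|A_{ij}|\le N^{-0.45}}A_{ij}^2\theta_j,\qquad\bar\Gamma=\mathbb E[\Gamma\mid Y].$$
Since $\mathbb E[\theta_j\mid Y]=1$, we have $\bar\Gamma\le\Lambda v_i^2$. By Cauchy–Schwarz and (10), the terms in question in row $i$ sum to at most
$$\Lambda^{-1/2}\tilde v_i\sqrt\Gamma\le v_i\tilde v_i+\tilde v_i|\Gamma-\bar\Gamma|^{1/2}.$$

Given $Y$, we can write $\Gamma=z\cdot v(\tilde Y)$ for a fixed vector $z$ with $|z|^2\le9\Lambda M^{-2}N^{-0.9}$. The conditional Gaussian Poincaré inequality, (12) and $M\ge N^{-0.01}$ give
$$\mathbb E|\Gamma-\bar\Gamma|\le3\sqrt{t\Lambda}\,M^{-1}N^{-0.11}\le MN^{-0.08}.$$
So class (d) contributes at most $2\rho(s)+4MN^{-0.04}$.

Let $\kappa=\min(0.04,1/(80t_2))$. Adding the four bounds in (13) gives
$$-\rho'(s)\le t\big(6\rho(s)+\Lambda^5\rho(3s)+8\Lambda MN^{-\kappa\epsilon}\big).$$
Take $C_0\ge70t_2$ and combine this with (14). For every $s>0$ we obtain
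$$\rho(s)\le\Lambda^5\rho(3s)+\Lambda MN^{-\kappa\epsilon}+M^{3/2}.\tag{15}$$

**Step 4: iteration.** By (10) and (13), $-\rho'\le t\Lambda\rho$. Hence $\rho(s_0)\ge M/(4e)$ at $s_0=1/(t\Lambda)$. Starting from $s_0$, apply (15) $O(\log\Lambda)$ times, until the argument is at least $3$. Since $\rho(3)\le M^{3/2}$, we get
$$M\le e^{O(\log^2\Lambda)}\big(MN^{-\kappa\epsilon}+M^{3/2}\big).$$
The implied constant depends only on $t_1$ and $t_2$. Dividing by $M$ and taking logarithms proves the proposition. ∎

**Proof of Theorem B on the AWGN channel.** Let $t_2$ be the signal-to-noise ratio. Choose $t_1<t_2$ with $\mathsf C(t_1)>\limsup R_n$. By Section 3, $L_0:=\log(1/M(t_1))\to\infty$.

Start at $t=t_1$. While $t\le t_2$ and $L=\log(1/M(t))\le0.01\log N$, increase $t$ by $2\epsilon$, where
$$\epsilon=\max\Big(L^{-2},\ \frac{5C_0(\log\log N)^2}{\log N}\Big).$$
We have $\log(L/\epsilon)\le\min(3\log L,2\log\log N)$. So for large $n$ the conclusion of Proposition 6 fails, and each step multiplies $M$ by less than $3/4$.

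The first $k$ steps increase $t$ by at most
$$2\sum_{i\ge0}\big(L_0+i\log\tfrac43\big)^{-2}+\frac{10C_0k(\log\log N)^2}{\log N}.$$
The first term tends to zero. Thus either $M(t_2)\le N^{-0.01}$, or $\Omega(\log N/(\log\log N)^2)$ steps are completed before time $t_2$. In both cases the claimed bound holds. ∎

## 5. Fading channels and the corollary

We first compare a general Gaussian channel with the AWGN channel of the same capacity.

Let $I_h(t)$ be the mutual information of the AWGN channel for an input with $\mathbb P(\pm1)\propto e^{\pm h}$. Thus $I_0=\mathsf C$. By the I–MMSE formula [18], $I_h'(t)$ is an absolute constant times
$$\frac{e^{-t/2}}{\cosh h}\,\mathbb E\operatorname{sech}(h+\sqrt t\,\xi),$$
where $\xi$ is a standard Gaussian scalar. Symmetrizing in $\xi$ shows that $I_h'(t)/I_0'(t)$ is the mean of
$$\frac{\cosh^2y}{\cosh^2y+\sinh^2h}$$
under the density proportional to $\operatorname{sech}(y)\,e^{-y^2/(2t)}$. The integrand is nondecreasing in $|y|$, and $|y|$ increases stochastically with $t$. So the ratio is nondecreasing, and $I_h$ is a convex function of $\mathsf C$.

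By Jensen's inequality, $\mathbb E\,\mathsf C(T)=\mathsf C(t)$ implies $\mathbb EI_h(T)\ge I_h(t)$ for every $h$. Now replace the channel one coordinate at a time, using $I(X;Y)=I(X;Y_{\sim i})+I(X_i;Y_i\mid Y_{\sim i})$. This is the usual argument for "more capable" channels [19]. It shows that *for every code, a Gaussian channel leaves no more conditional entropy than the AWGN channel of the same capacity.*

Let the given channel have capacity $\mathsf C_*$ and output $Y$. Obtain $Y^\eta$ by erasing each output independently with probability $\eta$. This is another Gaussian channel, of capacity $(1-\eta)\mathsf C_*$. Choose $\eta>0$ and $t$ with $\mathsf C(t)=(1-\eta)\mathsf C_*>\limsup R_n$.

Write $\mathsf H$ for entropy. Inequality (1), applied conditionally on $Y^\eta$, gives
$$\mathsf H(X\mid Y^\eta)\ge I(X;Y\mid Y^\eta)\ge\eta\sum_iI(X_i;Y_i\mid Y_{\sim i})\ge2\eta\,\mathsf C_*NP_b.\tag{16}$$
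For the last step, concavity shows that an input whose less likely value has probability $a$ carries information at least $2a\mathsf C_*$. Inequality (16) holds for every code; it also appears in [20, Lemma 7].

The comparison above and Fano's inequality give
$$\mathsf H(X\mid Y^\eta)\le Nh_2(M(t)/2).\tag{17}$$
Together with Sections 3 and 4, (16) and (17) prove Theorems A and B in full. ∎

**Proof of Corollary C.**

(1) Extended primitive narrow-sense BCH codes of length $N=2^m$ are affine-invariant, hence doubly transitive. Raising the designed distance by one lowers the dimension by at most $m$. So every limiting rate in $(0,1)$ occurs, and the minimum distance is $d=\Omega(N/\log N)$; see [1].

Decode each bit by MAP and then choose the nearest codeword. This fails only if at least $d/2$ bits are wrong. By Markov's inequality the failure probability is at most $2NP_b/d$, which tends to zero by Theorem B. Maximum-likelihood decoding does at least as well.

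Deleting the extension coordinate increases $\mathsf H(X\mid Y^\eta)$ by at most one bit. So (16) and (17) give the same conclusion for the unextended code.

For the exponential bound on the AWGN channel we use Gaussian isoperimetry, as in [21]. Let $\mathcal D$ be the Voronoi cell of a codeword, translated to the origin. It is convex and contains a centered ball of radius $\sqrt d$. Decoding succeeds when $W$ lies in the interior of $\sqrt t\,\mathcal D$.

Choose $t'<t$ with $\mathsf C(t')>\limsup R_n$. For large $n$, the set $\sqrt{t'}\,\mathcal D$ has Gaussian measure at least $1/2$. By convexity, $\sqrt t\,\mathcal D$ contains its neighborhood of radius $(\sqrt t-\sqrt{t'})\sqrt d$. The block error probability is therefore at most $\exp(-(\sqrt t-\sqrt{t'})^2d/2)$.

(2) These codes have coordinates indexed by $\mathbb Z_3^m$. They are invariant under translations, under negating any component of the index, and under permuting the components [8], [10, Lemma 2.1]. So they are transitive, with $\ell\ge\min_{1\le w\le m}\binom mw2^w\ge2m$. Apply Theorem A.

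(3) A binary cyclic code of odd length is invariant under $i\mapsto2i$. If $i\ne0$ has orbit size $k$, some prime factor of $N$ divides $2^k-1$. So $\ell$ is at least the base-two logarithm of the least prime factor of $N$. Apply Theorem A. ∎

## 6. What remains open

The proof does not cover the binary symmetric channel, for which I know no substitute for Lemma 1. Theorem A gives no rate of convergence, so it does not settle block error for BiD codes. All the results concern optimal decoding and do not provide an efficient decoder.
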